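\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand*{\C}{{\mathbb C}}
\newcommand*{\R}{{\mathbb R}}
\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\K}{\mathrm{K}}
\newcommand*{\CAT}{\mathrm{CAT}(0)}
\newcommand*{\Comp}{{\mathbb K}}
\newcommand*{\Proj}{{\mathsf P}}
\newcommand*{\Nul}{{\mathsf N}}
\newcommand*{\Dirac}{{\mathsf D}}
\newcommand*{\CI}{\langle\mathcal{CI}\rangle}
\newcommand*{\EI}{\langle\mathcal{EI}\rangle}
\newcommand*{\id}{\mathrm{id}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\bary}{bar}
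\DeclareMathOperator{\supp}{supp}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\defeq}{\mathrel{:=}}

\begin{document}

\title[Dual Dirac morphisms for complexes of groups]
{Dual Dirac morphisms for non-positively curved complexes of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a countable group acting on a $\CAT$ polyhedral complex
  with finitely many shapes of cells has a dual Dirac morphism if the cell
  stabilizers have one.  The complex need not be locally finite, and the
  action need not be proper or cocompact.  Hence the Baum-Connes assembly
  map with arbitrary coefficients is split injective for such groups, and
  they satisfy the Novikov conjecture.  This applies to all two-dimensional
  Artin groups.  The proof combines the scaling argument for the coarse
  co-assembly map with a non-linear substitute for quasi-central
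  approximate units.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Emerson and Meyer show in \cite{EM,EMdescent} that the analytic content of a
dual Dirac morphism is carried by operator valued functions of vanishing
variation.  They also show how to deform such functions on a scalable space:
composing with a contraction slows down the variation and, by homotopy
invariance, does not change the class in $\K$-theory.  Their spaces are
locally compact and their group actions are proper.  In this article we use
the same idea without either assumption.  Our purpose is to answer the
following question.  Suppose that a group is assembled, along a complex of
non-positive curvature, from groups to which the Dirac dual Dirac method
applies.  Does the method apply to the whole group?

\begin{thm}  \label{the:main}
  Let~$Y$ be a piecewise Euclidean or piecewise hyperbolic $\CAT$ complex
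  with finitely many isometry types of cells.  Let a countable group~$G$ act
  on~$Y$ by cellular isometries.  If the stabilizer of every cell has a dual
  Dirac morphism, then so has~$G$.
\end{thm}

The converse holds because dual Dirac morphisms restrict to subgroups.  A
group with a dual Dirac morphism has a split injective Baum-Connes assembly
map for all coefficient algebras (\cite{MN}), so that its higher signatures
are homotopy invariant.  The existence of a dual Dirac morphism is a real
restriction: by~\cite{OpenAI}, there is a finitely generated group whose
reduced assembly map is not injective.  Besides proving
Theorem~\ref{the:main}, we
\begin{enumerate}[(1)]
\item extend it to a class of actions on complete $\CAT$ spaces that carry no
  cell structure (Theorem~\ref{the:general});
\item establish a relative splitting theorem, which needs no hypothesis on
  the stabilizers (Theorem~\ref{the:relative});
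\item deduce the Novikov conjecture for non-positively curved complexes of
  groups with dual Dirac morphisms, and for Artin groups with a $\CAT$
  Deligne complex (Section~\ref{sec:applications}).
\end{enumerate}

For trees, such permanence results go back to Pimsner, Tu and Oyono-Oyono
(\cite{Pimsner,Tu,Oyono}).  In higher dimensions, dual Dirac morphisms have
been constructed for proper actions on Hadamard manifolds, on locally finite
Euclidean buildings and on bolic spaces of bounded geometry
(\cite{Kasparov,KS1,KS2}).  For cube complexes one can use the hyperplanes,
see \cite{HK,BGHN}.  The results of \cite{GWY,GWXY} on Hilbert-Hadamard
spaces dispense with local compactness.  They are rational, and they require
a metrically proper action and tangent cones that embed in Hilbert spaces,
which excludes branching.  The permanence theorems of \cite{Deng,GWYao} allow
an infinite stabilizer, but it has to be normal or commensurated.  As far as
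we know, the statement of Theorem~\ref{the:main} was open even for
two-dimensional complexes.  For Artin groups, the Novikov conjecture was known
for those of large type and for two-dimensional ones of hyperbolic type,
among others (see \cite{HO,BCGO,HH}).  We obtain it for all two-dimensional
Artin groups.

The obstacle to a direct scaling argument is the lack of local finiteness.
Let~$Y$ consist of infinitely many half-planes glued along a line, and scale
towards a point of this line.  The resulting Bott element looks the same on
all half-planes, so that it does not vanish at infinity.  We overcome this by
composing the scaling with a map $r\colon Y\to Y$ that has relatively compact
range and is almost equivariant on a prescribed ball.  Such maps exist for
every isometric action on a complete $\CAT$ space
(Proposition~\ref{pro:retraction}).  This is the main new ingredient.  It
plays the role that quasi-central approximate units play in~\cite{Kasparov},
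and that the weighted Bott-Dirac operators play in~\cite{HK}.

The remaining ingredients are borrowed.  The algebra in
Section~\ref{sec:algebra} is a variant of the one that Kasparov and Skandalis
attach to a simplicial complex in~\cite{KS1}.  Its local Bott homomorphisms
are modelled on the simplicial Poincar\'e duality of~\cite{EMEuler}.  Scalable
spaces are due to Higson and Roe (\cite{HR}), and our variation condition is
an equivariant relative of the weakly vanishing variation of
\cite[Section~8]{EM}.

Our method gives no information about surjectivity of the assembly map.  It
also uses the $\CAT$ inequality in an essential way, and we do not know
whether Theorem~\ref{the:main} holds for complexes with an injective metric.

\section{Actions of finite dimension}
\label{sec:actions}

We first fix some notation for $\CAT$ spaces.  Then we describe the actions
that we can handle.  Throughout, $G$ is a countable discrete group that acts
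by isometries on a complete $\CAT$ space~$Y$, and $y_0\in Y$ is a base point.

For $a,b\in Y$ and $\lambda\in[0,1]$, let $[a,b]_\lambda$ be the point on the
geodesic from $a$ to~$b$ at distance $\lambda\, d(a,b)$ from~$a$.  We have
\begin{align}
  \label{eq:cat}
  d(y,[a,b]_\lambda)^2
  &\le (1-\lambda)d(y,a)^2+\lambda d(y,b)^2-\lambda(1-\lambda)d(a,b)^2,
  \\ \label{eq:convex}
  d([a,b]_\lambda,[a',b']_\lambda) &\le (1-\lambda)d(a,a')+\lambda d(b,b').
\end{align}
Every non-empty bounded subset has a unique circumcenter (\cite{BH}).  Every
finitely supported probability measure~$\mu$ on~$Y$ has a barycenter
$\bary\mu$.  It is equivariant under isometries, and by
\cite[Theorem~6.3]{Sturm},
\begin{equation}  \label{eq:bary}
  d(\bary\mu,\bary\nu)\le\int d(a,b)\,d\pi(a,b)
  \qquad\text{for any coupling $\pi$ of $\mu$ and $\nu$.}
\end{equation}
A subgroup of~$G$ is called \emph{elliptic} if it has bounded orbits or,
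equivalently, fixes a point of~$Y$.  Finite subgroups are elliptic.

We equip the realization $\abs Z$ of a simplicial complex~$Z$ with the
$\ell^1$-distance of barycentric coordinates.  The \emph{carrier} of
$x\in\abs Z$ is the smallest simplex that contains~$x$.

\begin{defn}  \label{def:finite}
  The action of $G$ on~$Y$ has \emph{finite dimension} if there are a finite
  dimensional simplicial complex~$Z$ with a simplicial $G$-action and an
  equivariant, uniformly continuous map $p\colon Y\to\abs Z$ such that the
  preimages of the open stars of the vertices have uniformly bounded
  diameters.
\end{defn}

\begin{ex}  \label{exa:complex}
  Let $Y$ and~$G$ be as in Theorem~\ref{the:main}.  Then~$Y$ is complete by
  Bridson's theorem \cite[I.7.50]{BH}.  Let~$Z$ be the second barycentric
  subdivision of~$Y$ and let~$p$ be the identity map.  Since there are
  finitely many shapes, $p$ is uniformly Lipschitz on the cells and hence
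  Lipschitz, and the stars are uniformly bounded.  Thus the action has finite
  dimension.  Every elliptic subgroup stabilizes a cell.
\end{ex}

A \emph{coloring} of~$Z$ by $\{0,\dots,n\}$ assigns colors to the vertices in
such a way that the vertices of any simplex have distinct colors.

\begin{lemma}  \label{lem:normal}
  Suppose that the action has finite dimension.  After replacing~$Y$ by a
  non-empty, closed, convex, $G$-invariant subset, which does not change the
  elliptic subgroups, we can arrange the following.
  \begin{enumerate}[(1)]
  \item The complex~$Z$ is countable and has a $G$-invariant coloring by
    $\{0,\dots,n\}$ with $n$~odd.
  \item There are $R>0$ and an equivariant map $q\colon\abs Z\to Y$,
    continuous on each closed simplex, such that $d(y,q(z))\le R$ whenever~$z$
    lies in the closed carrier of~$p(y)$.
  \item The stabilizer of each simplex of~$Z$ is elliptic.
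  \end{enumerate}
\end{lemma}

\begin{proof}
  Replace~$Y$ by the closed convex hull of an orbit, which is separable.
  Replace~$Z$ by its barycentric subdivision, colored by dimension.  This
  makes the open stars smaller, and~$p$ remains uniformly continuous
  because~$Z$ is finite dimensional.  We may add an unused color to make~$n$
  odd.  Finally, keep only the carriers of the points of $p(Y)$ and their
  faces.

  The preimages~$U_v$ of the open stars now form a point finite cover of~$Y$
  by non-empty open sets.  Since~$Y$ is separable, there are countably many of
  them.  Let~$R$ bound their diameters and let~$c_v$ be the circumcenter
  of~$U_v$.  Put $q(z)\defeq\bary\sum_v z_v\delta_{c_v}$.  If~$v$ is a vertex
  of the carrier of~$p(y)$, then $y\in U_v$ and hence $d(y,c_v)\le R$.  Thus
  (2) follows from~\eqref{eq:bary}.  The stabilizer of a simplex fixes the
  image of its barycenter under~$q$.
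\end{proof}

\section{Scaling with compact range}
\label{sec:scaling}

In this section the action on~$Y$ is arbitrary.  Suppose for a moment that
the convex hulls of finite sets were compact.  Then we could exhaust an orbit
by compact convex sets and average the nearest point projections onto them.
This compactness is not available.  Instead we use finite sets, each of which
contains the midpoints of its predecessor.

\begin{prop}  \label{pro:retraction}
  Let $F\subseteq G$ be finite and let $\rho,\epsilon>0$.  There is a
  continuous map $r\colon Y\to Y$ with relatively compact range such that
  \begin{enumerate}[(1)]
  \item $d(r(y),y_0)\le d(y,y_0)+1$ for all $y\in Y$;
  \item $d(r(gy),gr(y))\le\epsilon$ for all $g\in F$ and all $y\in Y$ with
    $d(y,y_0)\le\rho$.
  \end{enumerate}
\end{prop}

\begin{proof}
  We may assume that $F=F^{-1}$ and $1\in F$.  Let
  $L\defeq\rho+\max_{g\in F}d(gy_0,y_0)$, and let~$Y_L$ be the closed ball of
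  radius~$L$ around~$y_0$.  It suffices to define~$r$ on~$Y_L$, since we can
  then compose it with the radial projection $Y\to Y_L$.  Choose
  $\lambda\in(0,1)$ with $L^2\lambda/(1-\lambda)\le1/2$.  Then choose
  $\delta>0$ and an integer~$N$ such that
  $$
  \kappa\defeq 3L^2/N+2L\delta+\delta^2
  \quad\text{satisfies}\quad
  2\sqrt\kappa\le\epsilon
  \quad\text{and}\quad
  \kappa\le\lambda(1-\lambda)/2.
  $$
  Define an increasing sequence of finite sets by $K_0\defeq\{y_0\}$ and
  $$
  K_{j+1}\defeq F\cdot K_j\cup
  \{[a,b]_{1/2},\,[a,b]_\lambda\mid a,b\in K_j\}.
  $$
  Let $d_j(y)$ be the distance from $y$ to~$K_j$.  Let $\mu_j(y)$ be the
  probability measure on~$K_j$ whose weight at~$a$ is proportional to
  $\max\{0,d_j(y)+\delta-d(y,a)\}$.  It depends continuously on~$y$.  We put
  $$
  \mu(y)\defeq\frac1N\sum_{j=1}^N\mu_j(y),
  \qquad r(y)\defeq\bary\mu(y).
  $$
  By~\eqref{eq:bary}, the map~$r$ is continuous.  Its range lies in a
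  continuous image of the simplex of probability measures on~$K_N$, which is
  compact.

  For $y\in Y_L$ and $j\ge1$, let
  $e_j(y)\defeq(d_{j-1}(y)+\delta)^2-d_{j+2}(y)^2$.  The sequence $d_j(y)$ is
  non-increasing and bounded by~$L$.  Hence $e_j(y)\ge0$, and a telescoping
  sum gives
  \begin{equation}  \label{eq:telescope}
    \frac1N\sum_{j=1}^N e_j(y)\le\kappa.
  \end{equation}

  To prove~(2), let $g\in F$ and $d(y,y_0)\le\rho$, so that $y,gy\in Y_L$.
  Let $a\in\supp\mu_j(y)$ and $b\in\supp\mu_j(gy)$.  Then $a$ and $g^{-1}b$
  belong to $K_{j+1}$.  Since $gK_{j-1}\subseteq K_j$, we have
  $d_j(gy)\le d_{j-1}(y)$.  Thus both $a$ and $g^{-1}b$ are within distance
  $d_{j-1}(y)+\delta$ of~$y$.  Their midpoint lies in $K_{j+2}$, so
  that~\eqref{eq:cat} yields
  $$
  d(ga,b)^2=d(a,g^{-1}b)^2\le4e_j(y).
  $$
  Couple $g_*\mu(y)$ and $\mu(gy)$ summand by summand.  Then \eqref{eq:bary},
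  the Cauchy-Schwarz inequality and~\eqref{eq:telescope} give
  $d(gr(y),r(gy))\le2\sqrt\kappa\le\epsilon$.

  To prove~(1), let $y\in Y_L$ and $a\in\supp\mu_j(y)$.  The point
  $[a,y_0]_\lambda$ lies in $K_{j+1}$.  Hence~\eqref{eq:cat} implies
  $$
  \lambda(1-\lambda)d(a,y_0)^2
  \le\lambda d(y,y_0)^2+d(y,a)^2-d_{j+1}(y)^2
  \le\lambda d(y,y_0)^2+e_j(y).
  $$
  We integrate this and use \eqref{eq:bary} and~\eqref{eq:telescope}:
  $$
  d(r(y),y_0)^2\le\int d(a,y_0)^2\,d\mu(y)(a)
  \le\frac{d(y,y_0)^2}{1-\lambda}+\frac{\kappa}{\lambda(1-\lambda)}
  \le d(y,y_0)^2+1. \qedhere
  $$
\end{proof}

Let $\mathcal K(Y)$ be the set of continuous maps $Y\to Y$ with relatively
compact range, equipped with the supremum metric.

\begin{defn}  \label{def:scaling}
  Let $H\subseteq G$ be a subgroup.  A \emph{compact $H$-scaling} is a
  continuous path $[1,\infty)\to\mathcal K(Y)$, $s\mapsto k_s$, with the
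  following properties:
  \begin{enumerate}[(a)]
  \item there is $C\ge0$ with $d(k_s(y),y_0)\le(1-1/s)\,d(y,y_0)+C$ for all $s$
    and~$y$;
  \item for each $g\in H$, we have
    $$
    \lim_{s\to\infty}\sup\{d(k_s(gy),gk_s(y))\mid d(y,y_0)\le s^2\}=0.
    $$
  \end{enumerate}
  A \emph{homotopy} of compact $H$-scalings is a continuous map
  $[1,\infty)\times[0,1]\to\mathcal K(Y)$ that satisfies (a) and~(b) uniformly
  in the second parameter.
\end{defn}

For instance, the constant map to a fixed point of~$H$, taken for all~$s$, is
a compact $H$-scaling.  We call it a \emph{constant} one.

\begin{prop}  \label{pro:scaling}
  There is a compact $G$-scaling.  If~$H$ is elliptic, then any compact
  $H$-scaling is homotopic to a constant one.
\end{prop}

\begin{proof}
  Let $(F_m)$ be an increasing sequence of finite sets with union~$G$.  For
  an integer $m\ge1$, let~$r_m$ be the map that
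  Proposition~\ref{pro:retraction} provides for $F_m$, $\rho=(m+1)^2$ and
  $\epsilon=1/m$.  For $s\in[m,m+1]$, put
  $$
  r_s(y)\defeq[r_m(y),r_{m+1}(y)]_{s-m},
  \qquad k_s(y)\defeq[r_s(y),y_0]_{1/s}.
  $$
  This is a continuous path in $\mathcal K(Y)$.  By~\eqref{eq:convex}, we have
  $d(r_s(y),y_0)\le d(y,y_0)+1$, so that (a) holds with $C=1$.  If $g\in F_m$
  and $d(y,y_0)\le s^2$, then~\eqref{eq:convex} also gives
  $$
  d(k_s(gy),gk_s(y))\le 1/m+d(y_0,gy_0)/s.
  $$
  This is~(b).  If~$H$ fixes~$y_1$ and $(k_s)$ is a compact $H$-scaling, let
  $k_{s,\lambda}(y)\defeq[k_s(y),y_1]_\lambda$.  By~\eqref{eq:convex}, this is
  a homotopy, with $C$ replaced by $C+d(y_0,y_1)$.
\end{proof}

\section{The Kasparov-Skandalis algebra}
\label{sec:algebra}

From now on we assume that the action has finite dimension, and we fix $Z$,
$n$, $p$, $q$ and~$R$ as in Lemma~\ref{lem:normal}.  We construct a
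$G$-$C^*$-algebra~$A$ that is built from algebras induced from elliptic
subgroups, and a Bott homomorphism into~$A$ for each point of~$Y$.

Let~$S$ be the set of simplices of~$Z$.  The \emph{type} of a simplex is the
set of colors of its vertices.  For $\tau\in S$, let~$S_\tau$ be the set of
simplices that contain~$\tau$.  The sets~$S_\tau$ are disjoint if~$\tau$ runs
through the simplices of a given type.  For a non-empty set~$J$ of colors,
we let
$$
B_J\defeq\bigoplus_{\text{$\tau$ of type $J$}}\Comp(\ell^2S_\tau)
\subseteq\Comp(\ell^2S).
$$
We write~$b_\tau$ for the component of $b\in B_J$ in $\Comp(\ell^2S_\tau)$.
If $J\subseteq J'$, then $B_{J'}\subseteq B_J$.  Let~$E$ be the open set of
$t=(t_0,\dots,t_n)\in\R^{n+1}$ with at least one positive coordinate, and let
$J(t)\defeq\{i\mid t_i\ge0\}$.

\begin{defn}
  We let
  $$
  A\defeq\{a\in C_0(E,\Comp(\ell^2S))\mid
  \text{$a(t)\in B_{J(t)}$ for all $t\in E$}\}.
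  $$
  The group~$G$ acts on~$A$ by permuting~$S$, and acts trivially on~$E$.
\end{defn}

The algebra~$A$ is separable.  Since $n+1$ is even, Bott periodicity and
Morita invariance turn the inclusion
$A\subseteq C_0(\R^{n+1})\otimes\Comp(\ell^2S)$ into a class
$$
D\in\KK^G(A,\C).
$$

We view $\KK^G$ as a triangulated category as in~\cite{MN}.  Let $\EI$ be the
localizing subcategory generated by the algebras $\Ind_H^GB$, where~$H$ is
elliptic and~$B$ is a separable $H$-$C^*$-algebra.

\begin{lemma}  \label{lem:induced}
  The algebra~$A$ belongs to $\EI$.
\end{lemma}

\begin{proof}
  The sets $E_k\defeq\{t\in E\mid\abs{J(t)}\ge k\}$, $1\le k\le n+2$, are
  closed in~$E$.  Define~$A_k$ like~$A$, with $E_k$ in place of~$E$.  Then
  $A_1=A$ and $A_{n+2}=0$.  The kernel of the restriction map
  $A_k\to A_{k+1}$ is
  $$
  \bigoplus_{\abs J=k}C_0(\{t\in E\mid J(t)=J\})\otimes B_J.
  $$
  This is a countable direct sum of algebras that are induced from
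  stabilizers of simplices, so it belongs to $\EI$.  An extension with an
  equivariant, completely positive, contractive section yields an exact
  triangle in $\KK^G$.  Hence it remains to find such a section
  $A_{k+1}\to A_k$ for $k\le n$.

  For $t\in E_k$, let $t_{(k+1)}$ be the $(k+1)$st largest coordinate of~$t$,
  and put
  $$
  m(t)\defeq\max\{0,-t_{(k+1)}\},
  \qquad
  \varrho(t)_i\defeq\max\{0,t_i\}+\min\{0,t_i+m(t)\}.
  $$
  Then~$\varrho$ is a continuous retraction $E_k\to E_{k+1}$ with
  $J(\varrho(t))\supseteq J(t)$.  It preserves the positive coordinates and
  changes the others by at most $m(t)$.  Thus it is proper on the set
  $\{m\le1\}$.  The required section maps $a\in A_{k+1}$ to the function
  $t\mapsto\max\{0,1-m(t)\}\cdot a(\varrho(t))$.
\end{proof}

Next we attach a point of~$Y$ to each component of each fiber of~$A$.  Let
$t\in E$ and let~$\tau$ be a simplex of type $J(t)$.  Let $z(\tau,t)$ be the
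point of the closed simplex~$\tau$ whose barycentric coordinates are
proportional to $(t_i)_{i\in J(t)}$, and let
$$
w(\tau,t)\defeq q(z(\tau,t))\in Y.
$$
We have $w(g\tau,t)=gw(\tau,t)$ for $g\in G$.

\begin{lemma}  \label{lem:central}
  Let $\phi\colon Y\to\C$ be bounded and continuous and let $a\in A$.  Then
  $$
  (\phi\cdot a)(t)_\tau\defeq\phi(w(\tau,t))\,a(t)_\tau
  $$
  defines an element $\phi\cdot a$ of~$A$.
\end{lemma}

\begin{proof}
  The compressions of~$a$ to finite subsets of~$S$ lie in~$A$ and converge
  to~$a$ in norm.  Moreover, $\norm{\phi\cdot a}\le\norm\phi\,\norm a$.  Hence
  it suffices to check that the matrix entries of $\phi\cdot a$ are continuous.
  Fix $\sigma,\sigma'\in S$.  The entry $a(t)_{\sigma\sigma'}$ vanishes
  outside the open set of those~$t$ for which $J(t)$ is contained in the type
  of~$\sigma$.  On this set, it gets multiplied by the value of $\phi\circ q$
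  at the point of~$\sigma$ whose coordinates are proportional to
  $\max\{0,t_i\}$.  This factor is bounded and continuous in~$t$.
\end{proof}

Now we define the Bott homomorphisms.  Let $c\defeq1/(4n+4)$ and
$U\defeq(-c,c)^{n+1}$.  Functions in $C_0(U)$ are extended by zero
to~$\R^{n+1}$.  Let $y\in Y$ and let $x=p(y)$ have the barycentric
coordinates~$x_v$.  Define $\hat x\in\R^{n+1}$ by $\hat x_i\defeq x_v$ if~$v$
is the vertex of color~$i$ in the carrier of~$x$, and $\hat x_i\defeq0$ if
there is no such vertex.  For $0<u<c$, the set
$\sigma_u(x)\defeq\{v\mid x_v>u\}$ is a non-empty face of the carrier of~$x$.
Let~$\nu_x$ be the distribution of $\sigma_u(x)$ for uniformly distributed
$u\in(0,c)$.  Let~$P_x$ be the projection onto the unit vector
$\nu_x^{1/2}\in\ell^2S$.  We put
$$
\theta_y(f)(t)\defeq f\bigl(t-\hat x+(2c,\dots,2c)\bigr)\,P_x,
\qquad f\in C_0(U),\ t\in E.
$$

\begin{prop}  \label{pro:theta}
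  The maps~$\theta_y$ are $*$-homomorphisms $C_0(U)\to A$ with the following
  properties.
  \begin{enumerate}[(1)]
  \item $g\cdot\theta_y(f)=\theta_{gy}(f)$ for all $g\in G$.
  \item For each~$f$ there is a non-decreasing function~$\omega_f$ with
    $\lim_{r\to0}\omega_f(r)=0$ and
    $\norm{\theta_y(f)-\theta_{y'}(f)}\le\omega_f(d(y,y'))$ for all
    $y,y'\in Y$.
  \item If $\theta_y(f)(t)_\tau\neq0$, then $d(y,w(\tau,t))\le R$.
  \item If a subgroup~$H$ fixes~$y$, then $D\circ[\theta_y]$ is the Bott
    equivalence in $\KK^H(C_0(U),\C)$.
  \end{enumerate}
\end{prop}

\begin{proof}
  If $\theta_y(f)(t)\neq0$, then $\hat x_i-3c<t_i<\hat x_i-c$ for all~$i$.
  Since $\hat x_i\ge4c$ for some~$i$, the function $\theta_y(f)$ is supported
  in a compact subset of~$E$.  Moreover, $i\in J(t)$ implies $\hat x_i>c$.
  Thus the carrier of~$x$ has a face~$\tau$ of type $J(t)$, and all
  $\sigma_u(x)$ contain~$\tau$.  Therefore,
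  $P_x\in\Comp(\ell^2S_\tau)\subseteq B_{J(t)}$.  This shows that~$\theta_y$
  maps into~$A$.  It also proves~(3) by Lemma~\ref{lem:normal}, because
  $z(\tau,t)$ lies in the closed carrier of~$x$.  Assertion~(1) is clear.

  The simplices $\sigma_u(x)$ and $\sigma_u(x')$ agree unless~$u$ lies between
  $x_v$ and~$x'_v$ for some vertex~$v$.  Hence
  $$
  \norm{\nu_x^{1/2}-\nu_{x'}^{1/2}}_2^2\le\norm{\nu_x-\nu_{x'}}_1
  \le2c^{-1}\norm{x-x'}_1.
  $$
  We also have $\norm{\hat x-\hat x'}_1\le\norm{x-x'}_1$.  Since $f$ and~$p$
  are uniformly continuous, we get~(2).

  Finally, view~$\theta_y$ as a map into $C_0(\R^{n+1})\otimes\Comp(\ell^2S)$.
  It is the tensor product of a translate of the inclusion
  $C_0(U)\subseteq C_0(\R^{n+1})$ and the projection onto the vector
  $\nu_x^{1/2}$.  If~$H$ fixes~$y$, then it fixes this vector.  This
  proves~(4).
\end{proof}

\section{Bott elements of vanishing variation}
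\label{sec:bott}

The homomorphism~$\theta_y$ is moved by~$G$.  To slow down this motion, we
let the point~$y$ depend on the position in~$A$ and use a compact scaling to
choose it.  For $k\in\mathcal K(Y)$ and $f\in C_0(U)$, we define
$$
\beta_k(f)(t)_\tau\defeq\theta_{k(w(\tau,t))}(f)(t)_\tau,
\qquad\text{$t\in E$, $\tau$ of type $J(t)$.}
$$
If~$k$ is constant with value~$y$, then $\beta_k=\theta_y$.

\begin{lemma}  \label{lem:beta}
  The map~$\beta_k$ is a $*$-homomorphism $C_0(U)\to A$, and
  $g\cdot\beta_k(f)=\beta_{gkg^{-1}}(f)$ for $g\in G$.  For
  $k,k'\in\mathcal K(Y)$, we have
  \begin{equation}  \label{eq:variation}
    \norm{\beta_k(f)-\beta_{k'}(f)}\le\sup_y\omega_f\bigl(d(k(y),k'(y))\bigr),
  \end{equation}
  where~$y$ runs through the points with $d(y,k(y))\le R$ or
  $d(y,k'(y))\le R$.
\end{lemma}

\begin{proof}
  Let $\epsilon>0$.  The closure of $k(Y)$ is compact.  Hence it carries a
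  finite partition of unity $(\phi_j)$ such that~$\phi_j$ is supported in the
  $\epsilon$-ball around some point~$y_j$.  By Lemma~\ref{lem:central}, the sum
  $\sum_j(\phi_j\circ k)\cdot\theta_{y_j}(f)$ belongs to~$A$.  Each of its
  components differs from the corresponding component of $\beta_k(f)$ by at
  most $\omega_f(\epsilon)$.  Letting $\epsilon\to0$, we get $\beta_k(f)\in A$.
  The map~$\beta_k$ is a $*$-homomorphism because each component is one.  The
  formula for the action follows from Proposition~\ref{pro:theta}(1).

  Let $y=w(\tau,t)$.  The components of $\beta_k(f)$ and $\beta_{k'}(f)$ at
  $(\tau,t)$ differ by at most $\omega_f(d(k(y),k'(y)))$.  By
  Proposition~\ref{pro:theta}(3), both vanish unless $k(y)$ or $k'(y)$ is
  within distance~$R$ of~$y$.  This gives~\eqref{eq:variation}.
\end{proof}

The restriction on~$y$ in~\eqref{eq:variation} is essential, because a map
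with bounded range cannot be almost equivariant everywhere if~$G$ has
unbounded orbits.

\begin{lemma}  \label{lem:invariant}
  Let $(k_s)$ be a compact $H$-scaling and let $f\in C_0(U)$.  Then
  $s\mapsto\beta_{k_s}(f)$ is norm continuous, and
  $$
  \lim_{s\to\infty}\norm{g\cdot\beta_{k_s}(f)-\beta_{k_s}(f)}=0
  \qquad\text{for all $g\in H$.}
  $$
  For a homotopy of compact $H$-scalings, this holds uniformly in the homotopy
  parameter.
\end{lemma}

\begin{proof}
  Continuity follows from~\eqref{eq:variation}.  If $d(y,k_s(y))\le R$, then
  condition~(a) of Definition~\ref{def:scaling} yields
  $d(y,y_0)\le R+(1-1/s)d(y,y_0)+C$, that is,
  \begin{equation}  \label{eq:ball}
    d(y,y_0)\le s(R+C).
  \end{equation}
  Now apply~\eqref{eq:variation} to $k_s$ and $gk_sg^{-1}$, and write the
  variable as $gy$.  We have to bound $d(k_s(gy),gk_s(y))$ for those~$y$ with
  $d(gy,k_s(gy))\le R$ or $d(y,k_s(y))\le R$.  By~\eqref{eq:ball}, they satisfy
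  $d(y,y_0)\le s(R+C)+d(gy_0,y_0)$.  This is at most~$s^2$ for large~$s$, so
  that condition~(b) applies.  All estimates are uniform along a homotopy.
\end{proof}

We pass from asymptotically invariant elements to $\KK$-theory by a boundary
map, as in the definition of the coarse co-assembly map; compare also
\cite[Section~7]{HK}.  Let~$B$ be a unital, separable $G$-$C^*$-algebra.  Let
$(e_s)_{s\ge1}$ be a norm continuous path of projections in $M_N(B)$ with
$\norm{g\cdot e_s-e_s}\to0$ for all $g\in G$.  Put $Q(s)\defeq e_s$ for $s\ge1$
and $Q(s)\defeq se_1$ for $0<s\le1$.  Then~$Q$ is a self-adjoint operator on
the Hilbert module $C_0((0,\infty),B)^N$.  The operators $Q^2-Q$ and
$g\cdot Q-Q$ lie in $C_0((0,\infty),M_N(B))$, that is, they are compact.  Thus
$2Q-1$ is an odd Kasparov cycle, and it defines a class
$$
[(e_s)]\in\KK^G_1\bigl(\C,C_0((0,\infty),B)\bigr)\cong\KK^G(\C,B).
$$
This construction is natural in~$B$ and commutes with restriction to
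subgroups.  Applying it to $C([0,1],B)$, we see that it is homotopy invariant.
If the path is constant and invariant, the cycle is the exterior product of
the projection and a generator of $\KK_1(\C,C_0((0,\infty)))$, up to a
degenerate summand.  We fix the sign so that we get the class of the projection
in this case.

\begin{thm}  \label{the:eta}
  There is $\eta\in\KK^G(\C,A)$ such that
  $\gamma\defeq D\circ\eta\in\KK^G(\C,\C)$ restricts to $1\in\KK^H(\C,\C)$ for
  every elliptic subgroup~$H$.
\end{thm}

\begin{proof}
  We write $B^+$ for the unitalization of~$B$.  Choose a projection
  $e\in M_N(C_0(U)^+)$ with scalar part~$e_\infty$ such that $[e]-[e_\infty]$
  is the Bott generator of $\K_0(C_0(U))$.  Let $(k_s)$ be a compact
  $G$-scaling and let $e_s\defeq\beta_{k_s}^+(e)\in M_N(A^+)$.  By
  Lemma~\ref{lem:invariant}, this path is continuous and asymptotically
  invariant.  Its scalar part is~$e_\infty$.  By split exactness,
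  $$
  \eta\defeq[(e_s)]-[e_\infty]
  \in\ker\bigl(\KK^G(\C,A^+)\to\KK^G(\C,\C)\bigr)=\KK^G(\C,A).
  $$
  Let~$H$ be elliptic.  By Proposition~\ref{pro:scaling}, $(k_s)$ is homotopic
  as a compact $H$-scaling to a constant one, whose value~$y_1$ is fixed
  by~$H$.  By Lemma~\ref{lem:invariant} and homotopy invariance, the
  restriction of~$\eta$ to~$H$ is $(\theta_{y_1})_*([e]-[e_\infty])$.  Now
  Proposition~\ref{pro:theta}(4) finishes the proof.
\end{proof}

\section{Existence of dual Dirac morphisms}
\label{sec:dual}

The rest of the argument is formal.  We begin with the result that does not
involve the stabilizers.  A morphism in $\KK^G$ is called an \emph{elliptic
equivalence} if it becomes invertible in $\KK^H$ for every elliptic
subgroup~$H$.

\begin{thm}  \label{the:relative}
  Let~$G$ act on a complete $\CAT$ space by an action of finite dimension.
  Let $f\in\KK^G(B',B)$ be an elliptic equivalence with $B'\in\EI$.  Then~$f$
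  has a left inverse in $\KK^G$.  In particular,
  $\K_*(B'\rtimes G)\to\K_*(B\rtimes G)$ is split injective, both for full and
  for reduced crossed products.
\end{thm}

The last map is the assembly map relative to the family of elliptic
subgroups, in the approach to assembly maps of~\cite{MN}.

\begin{proof}
  We have $(\Ind_H^GB_0)\otimes B_1\cong\Ind_H^G(B_0\otimes\Res_G^HB_1)$.  Hence
  tensoring with an object of $\EI$ makes any elliptic equivalence invertible.
  By Lemma~\ref{lem:induced} and Theorem~\ref{the:eta}, both $\id_A\otimes f$
  and $\gamma\otimes\id_{B'}$ are invertible.  Let
  $$
  f'\defeq(D\otimes\id_{B'})\circ(\id_A\otimes f)^{-1}\circ(\eta\otimes\id_B).
  $$
  Then $f'\circ f=\gamma\otimes\id_{B'}$, so that
  $(\gamma\otimes\id_{B'})^{-1}\circ f'$ is a left inverse for~$f$.
\end{proof}

We now recall what we need from \cite[Sections 4, 8 and~10]{MN}.  Let $\CI$ be
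the localizing subcategory of $\KK^G$ generated by algebras induced from finite
subgroups.  An object is \emph{weakly contractible} if it restricts to zero
over every finite subgroup.  A \emph{weak equivalence} is a morphism with a
weakly contractible cone.  There is an exact triangle
$$
\Sigma\Nul\longrightarrow\Proj\overset{\Dirac}\longrightarrow\C
\longrightarrow\Nul
$$
with $\Proj\in\CI$ and~$\Nul$ weakly contractible.  A \emph{dual Dirac
morphism} is a left inverse of~$\Dirac$.  We use the following facts.
\begin{enumerate}[(i)]
\item Both $\CI$ and the class of weakly contractible objects are preserved by
  tensor products with arbitrary objects and by restriction to subgroups.  In
  particular, dual Dirac morphisms restrict to subgroups.
\item A weak equivalence between objects of $\CI$ is invertible.
\item If~$G$ has a dual Dirac morphism, then $\KK^G_*(N',P')=0$ for all weakly
  contractible~$N'$ and all $P'\in\CI$.
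\end{enumerate}

\begin{thm}  \label{the:general}
  Let~$G$ act on a complete $\CAT$ space~$Y$ by an action of finite dimension.
  If the stabilizer of every point of~$Y$ has a dual Dirac morphism, then so
  has~$G$.
\end{thm}

\begin{proof}
  By~(i), every elliptic subgroup~$H$ has a dual Dirac morphism.  Let
  $P'\in\CI$.  Since~$G$ is discrete, induction is left adjoint to restriction.
  Hence (i) and~(iii) give
  $$
  \KK^G_*\bigl((\Ind_H^GB)\otimes\Nul,P'\bigr)
  \cong\KK^H_*(B\otimes\Res_G^H\Nul,\Res_G^HP')=0
  $$
  for any separable $H$-$C^*$-algebra~$B$.  The objects~$A'$ with
  $\KK^G_*(A'\otimes\Nul,P')=0$ form a localizing subcategory.  It contains
  $\EI$ and hence~$A$, by Lemma~\ref{lem:induced}.  Take $P'=A\otimes\Proj$ and
  apply $\KK^G(\,\cdot\,,P')$ to the tensor product of~$A$ with the triangle
  above.  We obtain $\pi\in\KK^G(A,A\otimes\Proj)$ with
  $\pi\circ(\id_A\otimes\Dirac)=\id_{A\otimes\Proj}$.  Put
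  $$
  \eta'\defeq(D\otimes\id_\Proj)\circ\pi\circ\eta\in\KK^G(\C,\Proj).
  $$
  Since $\eta\circ\Dirac=(\id_A\otimes\Dirac)\circ(\eta\otimes\id_\Proj)$, we
  get $\eta'\circ\Dirac=\gamma\otimes\id_\Proj$.  Finite subgroups are elliptic,
  so that this is a weak equivalence by Theorem~\ref{the:eta}.  It is
  invertible by~(ii).  Thus $(\gamma\otimes\id_\Proj)^{-1}\circ\eta'$ is a dual
  Dirac morphism for~$G$.
\end{proof}

Theorem~\ref{the:main} follows from Theorem~\ref{the:general} and
Example~\ref{exa:complex}.

\begin{rmk}
  Some finiteness hypothesis on the cells is necessary in
  Theorem~\ref{the:main}.  Any countable group~$G$ acts with finite stabilizers
  on the full simplex with vertex set~$G$.  This is a convex subset of
  $\ell^2(G)$, and thus a piecewise Euclidean $\CAT$ complex with one type of
  cell in each dimension.  But the group constructed in~\cite{OpenAI} has no
  dual Dirac morphism.
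\end{rmk}

\section{Complexes of groups and Artin groups}
\label{sec:applications}

The groups with a dual Dirac morphism include all countable groups that embed
uniformly in a Hilbert space, and hence all countable linear groups
(\cite{EM,GHW}).  Any of these may serve as local groups in the following
result.

\begin{cor}  \label{cor:complexes}
  Let~$G$ be the fundamental group of a non-positively curved complex of
  countable groups, in the sense of \cite[III.$\mathcal C$.4]{BH}, over a
  countable, connected, piecewise Euclidean or piecewise hyperbolic complex
  with finitely many shapes of cells.  If all local groups have dual Dirac
  morphisms, then so has~$G$.  Hence the Baum-Connes assembly map for~$G$ is
  split injective for all coefficient algebras, and~$G$ satisfies the Novikov
  conjecture.
\end{cor}

\begin{proof}
  By \cite[III.$\mathcal C$.4.17]{BH}, the complex of groups is developable,
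  and its simply connected development is a $\CAT$ complex with the same shapes
  of cells.  The cell stabilizers are conjugates of the local groups.  Apply
  Theorem~\ref{the:main}.
\end{proof}

A standard parabolic subgroup of an Artin group is called \emph{spherical} if
the corresponding Coxeter group is finite.  The \emph{Deligne complex} is the
realization of the poset of cosets of the spherical standard parabolic
subgroups.  It carries the piecewise Euclidean Moussong metric, and the Artin
group acts on it by cellular isometries with compact quotient (\cite{CD}).
The complex is not locally finite unless it is a point, and the stabilizers are
infinite in general.  An Artin group is \emph{two-dimensional} if its spherical
standard parabolic subgroups have rank at most two.  It is \emph{locally
reducible} if this holds for the irreducible ones.

\begin{cor}  \label{cor:Artin}
  A finitely generated Artin group whose Deligne complex is $\CAT$ for the
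  Moussong metric has a dual Dirac morphism and satisfies the Novikov
  conjecture.  This is the case for all two-dimensional Artin groups and, more
  generally, for all locally reducible Artin groups.
\end{cor}

\begin{proof}
  There are finitely many orbits of cells.  The cell stabilizers are conjugates
  of spherical standard parabolic subgroups.  These are linear by
  \cite{CW,Digne}, so that they have dual Dirac morphisms.  Hence
  Theorem~\ref{the:main} applies.  The Moussong metric is $\CAT$ in the
  two-dimensional case by~\cite{CD} and in the locally reducible case
  by~\cite{Charney}.
\end{proof}

Charney and Davis conjecture in~\cite{CD} that the Moussong metric is always
$\CAT$.  By Corollary~\ref{cor:Artin}, their conjecture implies the Novikov
conjecture for all Artin groups.  Theorem~\ref{the:main} can also be iterated.
Therefore, it suffices to let each non-spherical Artin group act on some $\CAT$
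complex with finitely many shapes, with Artin groups of smaller rank as cell
stabilizers.  Hierarchies of this kind are studied by Hoda and Huang
in~\cite{HodaHuang}.  Some of their complexes carry injective metrics instead
of $\CAT$ metrics, and it would be interesting to extend
Proposition~\ref{pro:retraction} to these.

\begin{thebibliography}{99}

\bibitem{BCGO} M.~Blufstein, V.~Chepoi, H.~Gui and D.~Osajda,
  \emph{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem{BH} M.~R. Bridson and A.~Haefliger,
  \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319,
  Springer, 1999.

\bibitem{BGHN} J.~Brodzki, E.~Guentner, N.~Higson and S.~Nishikawa,
  \emph{On the Baum-Connes conjecture for groups acting on CAT(0)-cubical
  spaces}, Int. Math. Res. Not. (2021).

\bibitem{Charney} R.~Charney, \emph{The Tits conjecture for locally reducible
  Artin groups}, Internat. J. Algebra Comput. \textbf{10} (2000), 783--797.

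\bibitem{CD} R.~Charney and M.~W. Davis, \emph{The $K(\pi,1)$-problem for
  hyperplane complements associated to infinite reflection groups},
  J. Amer. Math. Soc. \textbf{8} (1995), 597--627.

\bibitem{CW} A.~M. Cohen and D.~B. Wales, \emph{Linearity of Artin groups of
  finite type}, Israel J. Math. \textbf{131} (2002), 101--123.

\bibitem{Deng} J.~Deng, \emph{The Novikov conjecture and extensions of coarsely
  embeddable groups}, arXiv:1910.05381.

\bibitem{Digne} F.~Digne, \emph{On the linearity of Artin braid groups},
  J. Algebra \textbf{268} (2003), 39--57.

\bibitem{EM} H.~Emerson and R.~Meyer, \emph{Dualizing the coarse assembly map},
  J. Inst. Math. Jussieu \textbf{5} (2006), 161--186; arXiv:math/0401227.

\bibitem{EMEuler} H.~Emerson and R.~Meyer, \emph{Euler characteristics and Gysin
  sequences for group actions on boundaries}, Math. Ann. \textbf{334} (2006),
  853--904.

\bibitem{EMdescent} H.~Emerson and R.~Meyer, \emph{A descent principle for the
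  Dirac dual Dirac method}, Topology \textbf{46} (2007), 185--209.

\bibitem{GWXY} S.~Gong, J.~Wu, Z.~Xie and G.~Yu, \emph{The Novikov conjecture,
  the group of diffeomorphisms and continuous fields of Hilbert-Hadamard
  spaces}, arXiv:2310.01219.

\bibitem{GWY} S.~Gong, J.~Wu and G.~Yu, \emph{The Novikov conjecture, the group
  of volume preserving diffeomorphisms and Hilbert-Hadamard spaces},
  Geom. Funct. Anal. \textbf{31} (2021), 206--267.

\bibitem{GHW} E.~Guentner, N.~Higson and S.~Weinberger, \emph{The Novikov
  conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci.
  \textbf{101} (2005), 243--268.

\bibitem{GWYao} L.~Guo, H.~Wang and X.~Yao, \emph{The K-theory of maximal and
  reduced Roe algebras for Hecke pairs with equivariant coarse embeddings},
  arXiv:2601.14682.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for
  groups which act properly and isometrically on Hilbert space}, Invent. Math.
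  \textbf{144} (2001), 23--74.

\bibitem{HR} N.~Higson and J.~Roe, \emph{On the coarse Baum-Connes conjecture},
  in: Novikov conjectures, index theorems and rigidity, Vol.~2, London Math.
  Soc. Lecture Note Ser. 227, 1995, 227--254.

\bibitem{HodaHuang} N.~Hoda and J.~Huang, \emph{From trees to tripods: proof of
  $K(\pi,1)$ for Artin groups with $ABI$-type spherical parabolics},
  arXiv:2602.17983.

\bibitem{HH} C.~Horbez and J.~Huang, \emph{Boundary amenability and measure
  equivalence rigidity among two-dimensional Artin groups of hyperbolic type},
  arXiv:2004.09325.

\bibitem{HO} J.~Huang and D.~Osajda, \emph{Large-type Artin groups are
  systolic}, Proc. Lond. Math. Soc. \textbf{120} (2020), 95--123.

\bibitem{Kasparov} G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov
  conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{KS1} G.~Kasparov and G.~Skandalis, \emph{Groups acting on buildings,
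  operator $K$-theory, and Novikov's conjecture}, $K$-Theory \textbf{4} (1991),
  303--337.

\bibitem{KS2} G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on
  ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. \textbf{158}
  (2003), 165--206.

\bibitem{MN} R.~Meyer and R.~Nest, \emph{The Baum-Connes conjecture via
  localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem{OpenAI} OpenAI, \emph{A torsion-free counterexample to reduced
  Baum-Connes injectivity}, preprint, September 2026,
  \texttt{github.com/openai/math}.

\bibitem{Oyono} H.~Oyono-Oyono, \emph{Baum-Connes conjecture and group actions
  on trees}, $K$-Theory \textbf{24} (2001), 115--134.

\bibitem{Pimsner} M.~Pimsner, \emph{$KK$-groups of crossed products by groups
  acting on trees}, Invent. Math. \textbf{86} (1986), 603--634.

\bibitem{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of
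  nonpositive curvature}, Contemp. Math. \textbf{338} (2003), 357--390.

\bibitem{Tu} J.-L. Tu, \emph{The Baum-Connes conjecture and discrete group
  actions on trees}, $K$-Theory \textbf{17} (1999), 303--318.

\end{thebibliography}

\end{document}
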